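\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem*{Cor*}{\textsc{Corollary}}
\newtheorem*{Rem*}{\textsc{Remark}}
\newcommand{\e}{\varepsilon}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{Anharmonic Oscillators with Prescribed Monodromy. Uniform localization in every degree and the Shapiro-Tater conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that Bohr-Sommerfeld-Boutroux conditions locate all polynomial Schr\"odinger equations with a given monodromy, up to an error in the actions that is bounded in terms of the degree alone. There is no large parameter, the Stokes graph is arbitrary and turning points may collide. As an application we prove the conjecture of Shapiro and Tater in a stronger form: the level crossings of the quasi-exactly solvable quartic oscillator can be paired with the zeros of the Yablonskii-Vorob'ev polynomial so that, without any rescaling, the distances tend uniformly to zero.
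\end{abstract}

\section{Statement of Main Result}

Masoero showed in \cite{M1} that the poles of the int\'egrale tritronqu\'ee of $y''=6y^2-z$ correspond to the cubic oscillators with a certain monodromy. The WKB approximation turns this condition into two equations for the periods of the potential, the Bohr-Sommerfeld-Boutroux (B-S-B) system. In \cite{M2} he proved that its solutions approximate poles when the two quantum numbers grow with a fixed ratio.

Behind these papers lies a general question. Which equations
\begin{equation}\label{eq:S}
\psi''(\lambda)=V(\lambda)\psi(\lambda),\qquad V=\lambda^d+a_2\lambda^{d-2}+\dots+a_d,\qquad d\geq3,
\end{equation}
have a given monodromy, and does the WKB approximation locate all of them?

Put $N=d+2$. The ratio $f$ of two independent solutions has a limit $w_j\in\bb{CP}^1$ in each Stokes sector $S_j=\{|\arg\lambda-2\pi j/N|<\pi/N\}$, $j\in\bb Z_N$, and $w_j\neq w_{j+1}$. The configuration $w=(w_j)$, up to M\"obius transformations, is the \emph{monodromy} of $V$.

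We view the indices as the vertices of an $N$-gon, and identify a triangulation $T$ with its $d-1$ diagonals. We call $T$ \emph{admissible} for $w$ if none of its diagonals joins equal values. In that case $w$ is determined by the cross-ratios
\begin{equation}\label{eq:X}
X_e=\frac{(w_i-w_l)(w_j-w_k)}{(w_i-w_j)(w_k-w_l)}\in\bb C^*,\qquad e=(i,k)\in T,
\end{equation}
where $i,j,k,l$ is the quadrilateral around $e$, read counterclockwise.

Let $\xi=\int2\sqrt V\,d\lambda$. The level lines of $\im\xi$ and $\re\xi$ are the horizontal and vertical trajectories. The horizontal trajectories joining a non-adjacent pair $e$ of sectors fill a strip of height $h_e(V)\geq0$. Likewise, the vertical ones joining a non-adjacent pair $e$ of the rays between the sectors fill a strip of width $v_e(V)\geq0$. These numbers determine $V$ (Lemma \ref{lem:cl}).

\begin{Def}
The \emph{action distance} between two potentials is
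$$\dist(V,V')=\max_e|h_e(V)-h_e(V')|+\max_e|v_e(V)-v_e(V')| .$$
\end{Def}

Let $\bb H$ be the upper half-plane. For each $T$ and $\chi\in\overline{\bb H}{}^T$ there is a potential $Q_T(\chi)$ whose horizontal strips are arranged according to $T$ and whose periods are $\oint_{c_e}\sqrt V\,d\lambda=\chi_e$. The cycle $c_e$ encircles the two turning points on the boundary of the strip $e$ (Section \ref{sec:cl}).

\begin{Def}
The solutions of the \emph{B-S-B system} of $w$ are the potentials $Q_T(\chi)$ with $T$ admissible and
\begin{equation}\label{eq:bsb}
\chi_e=\log X_e(w)+2\pi i\,n_e,\qquad 0\leq\im\log X_e<2\pi,\qquad n_e=0,1,2,\dots
\end{equation}
\end{Def}

For the tritronqu\'ee, $d=3$, $w_1=w_3$ and $w_2=w_4$. Only one $T$ is admissible, both cross-ratios equal $-1$, and (\ref{eq:bsb}) is the system of \cite{M1,M2}.

Thurston's grafting attaches to the same data a second potential $P_T(\chi)$, whose cross-ratios are exactly $e^{\chi_e}$. Gupta and Mj \cite{GM} proved that every potential arises in this way (Section \ref{sec:ex}). This classifies the potentials with a given monodromy, but does not say where they are. Our main result locates them.

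\begin{Thm}[Main Theorem]\label{thm:main}
There is a constant $C$, depending only on $d$, such that for every $T$ and every $\chi\in\overline{\bb H}{}^T$
$$\dist\big(P_T(\chi),Q_T(\chi)\big)\leq C .$$
If moreover $H=\min_e\im\chi_e\geq C$, then $P_T(\chi)=Q_T(Z)$ with $|Z-\chi|\leq C/H$.
\end{Thm}

\begin{Cor*}
For every monodromy $w$, each potential with monodromy $w$ lies within action distance $C$ of the solution of the B-S-B system with the same $T$ and the same quantum numbers, and conversely. If $\mathcal N(w)$ triangulations are admissible, the number of these potentials with $\sum_eh_e\leq R$ is
$$\frac{\mathcal N(w)}{(d-1)!}\Big(\frac R{2\pi}\Big)^{d-1}+O(R^{d-2}).$$
\end{Cor*}

The classical WKB method gives $X_e\sim e^{Z_e}$ when one rescales a potential with simple turning points and a fixed Stokes graph \cite{Fe,GMN,Al}. This is also the setting of \cite{M2}. The estimates break down as turning points approach each other, and each kind of collision requires its own comparison equation. Theorem \ref{thm:main} covers all of them at once. The closest result we know is due to Dumas \cite{D1}. On a fixed compact Riemann surface, he compares the Schwarzian of a projective structure with the quadratic differential defined by its bending lamination. Here the surface is not compact and all the coefficients vary. We do not compute the constant $C$.

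Our application concerns the quartic $V=\lambda^4+t\lambda^2+c\lambda+E$. For $c=2n+2$ it has $n+1$ levels $E$, counted with multiplicity, with an eigenfunction $p(\lambda)e^{\lambda^3/3+t\lambda/2}$, where $p$ is a polynomial of degree $n$ \cite{BB}. Let $\Delta_n(t)$ be their discriminant. Let $Y_n(t)$ be the Yablonskii-Vorob'ev polynomials,
$$Y_0=1,\qquad Y_1=t,\qquad Y_{n+1}Y_{n-1}=tY_n^2-4(Y_nY_n''-Y_n'^2),$$
whose zeros are the poles of the rational solutions of Painlev\'e II. Shapiro and Tater \cite{ST} conjectured that the zero sets of $\Delta_n$ and $Y_n$, divided by $n^{2/3}$, coincide in the limit. Bertola, Chavez-Heredia and Grava \cite{BCG}, whose normalization we use, compared the two families of WKB conditions and explained why the lattices match near the origin.

\begin{Thm}\label{thm:ST}
The zeros $t_{\mathbf n}$ of $\Delta_n$, counted with multiplicity, and the zeros $t'_{\mathbf n}$ of $Y_n$ can both be labelled by the triples $\mathbf n$ of non-negative integers with sum $n-1$, in such a way that
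$$\max_{\mathbf n}|t_{\mathbf n}-t'_{\mathbf n}|\leq C\,n^{-2/15}(\log n)^{4/5},\qquad n\geq2 .$$
\end{Thm}

Thus the two sets, of diameter comparable to $n^{2/3}$, approach each other even before rescaling, up to their edges and corners.

Several ideas come from elsewhere. Errors that decay like the inverse square of the flat distance to the zeros are used in \cite{D2}. Grafted surfaces are compared with flat ones in \cite{Gu}. Spectral curves are parametrized by asymptotic values in \cite{EG}. Lemma \ref{lem:tau} adapts a computation of Scannell and Wolf \cite{SW}.

Sections 2 and 3 prove Theorem \ref{thm:main}, and Section 4 proves Theorem \ref{thm:ST}. The letter $C$ denotes constants that depend only on $d$.

\section{Proof}

\subsection{Monodromy of the Schr\"odinger Equation}\label{sec:mon}

We use the following facts from \cite{Si}. For each $j$ there is a solution $\psi_j$, entire in the coefficients of $V$, with
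\begin{equation}\label{eq:sib}
\psi_j=\mathrm{const}\cdot V^{-1/4}e^{-\xi/2}(1+o(1))
\end{equation}
in closed subsectors of $|\arg\lambda-2\pi j/N|<3\pi/N$. Here $\re\xi\to+\infty$ in $S_j$. The asymptotics are locally uniform in the coefficients. In closed subsectors of $S_j$, a solution independent of $\psi_j$ behaves like a multiple of $V^{-1/4}e^{\xi/2}$.

The Wronskian $W_{ik}$ of $\psi_i$ and $\psi_k$ vanishes exactly when $w_i=w_k$, and
\begin{equation}\label{eq:XW}
X_e=\frac{W_{jk}W_{il}}{W_{ij}W_{kl}} .
\end{equation}
The function $f$ has Schwarzian derivative $-2V$. It has no critical points, and its inverse has one logarithmic singularity for each sector.

\subsection{Classical Actions}\label{sec:cl}

Fix $T$ and $Z\in\overline{\bb H}{}^T$. For each diagonal $e$ take the strip $0\leq\im\zeta\leq\im Z_e$, possibly of height zero, with marked points $0$ and $Z_e$. For each side take the half-plane $\im\zeta\geq0$ with marked point $0$. These are the $2d+1$ \emph{flat pieces}.

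If $(i,j,k)$ is a triangle of $T$, read counterclockwise, the line $\im\zeta=0$ of the piece $(i,k)$ faces this triangle, and $\re\zeta$ increases from the vertex $i$ to the vertex $k$. Seen from the triangle on the other side of a strip, the coordinate is $Z_e-\zeta$.

Glue the three lines facing each triangle isometrically into a tripod centred at the marked points. The result is a plane with a polynomial quadratic differential. In a unique coordinate $\lambda$ we have $d\zeta^2=4V\,d\lambda^2$, with $V$ as in (\ref{eq:S}) and with the vertex $j$ in $S_j$. This defines $V=Q_T(Z)$; see \cite{St,BS}.

The distance $\delta_V$ of the flat metric $|d\xi|$ is complete and CAT(0). Projection onto a geodesic $\gamma(s)$, parametrized by length, therefore decreases distances. Hence for every point $p$ there is an $s_p$ with
\begin{equation}\label{eq:proj}
\delta_V(\gamma(s),p)\geq|s-s_p| .
\end{equation}

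For $\nu\in\{\re,\im\}$ let $\delta_V^\nu(x,y)$ be the infimum of $\int|\nu(d\xi)|$ over the paths from $x$ to $y$. It is attained on the geodesic \cite{St}. The quotient of the plane by $\delta^\nu_V=0$ is a planar tree with $N$ ends.
\begin{itemize}
\item For $\nu=\re$, the ends are the sectors and the finite edges have lengths $v_e$.
\item For $\nu=\im$, the ends are the rays between the sectors and the finite edges have lengths $h_e$.
\end{itemize}
Take points $x_a$ far out in the ends and put $D_{ab}=\delta^\nu_V(x_a,x_b)$. The edge that separates the ends $a+1,\dots,b$ from the others has length
\begin{equation}\label{eq:four}
\tfrac12\,(D_{ab}+D_{a+1,b+1}-D_{a,b+1}-D_{a+1,b}),
\end{equation}
and this expression vanishes if there is no such edge.

\begin{Lem}\label{lem:cl}
A potential $V$ has the form $Q_T(Z)$ if and only if $T$ contains all diagonals with $h_e(V)>0$. In that case $h_e=\im Z_e$ for $e\in T$, the widths $v$ are a Lipschitz function of $\re Z$ alone, and $\re Z$ is a linear function of $v$. The map $Q_T$ is continuous, and biholomorphic from $\bb H^T$ onto an open set.
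\end{Lem}

\begin{proof}
The horizontal trajectories through the zeros form finitely many trees, which cut the plane into strips and half-planes. The strips give non-crossing diagonals. Complete these to a triangulation. Each added diagonal is a strip of height zero running along one of the trees, and the marked points are the centres of the tripods spanned by three ends. This presents $V$ as $Q_T(Z)$.

The gluing of the vertical trajectories involves only $\re Z$, in a piecewise linear way. In the tree of $\delta^{\re}_V$ the marked point of a triangle is the centre of the tripod spanned by its vertices. Hence $2\re Z_e=D_{jk}+D_{il}-D_{ij}-D_{kl}$, which is linear in $v$.

So $V\mapsto(h,v)$ is injective. It is continuous by (\ref{eq:four}) and homogeneous under rescaling of $\lambda$. It is therefore proper, and a homeomorphism onto its image. Thus $Q_T$ is continuous. On $\bb H^T$ its inverse is given by periods, which are holomorphic.
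\end{proof}

\subsection{Exact Actions}\label{sec:ex}

Take the same flat pieces, with $\chi$ in place of $Z$. Instead of a tripod, glue in a hyperbolic ideal triangle, matching the marked points with the points where the inscribed circle touches the sides.

We realize the triangle $(i,j,k)$ in $\bb H$ with a coordinate $F$ and vertices $0,1,\infty$. The piece $(i,k)$ is attached by
\begin{equation}\label{eq:zeta}
\zeta=\log F-i\pi/2 .
\end{equation}
The charts $F$ define a projective structure on the glued surface $G_T(\chi)$. The hyperbolic metrics of the triangles and the metrics $|d\zeta|$ together form the \emph{Thurston metric}.

\begin{Thm}[Thurston; \cite{KP}, {\cite[Theorem 1.2]{GM}}]\label{thm:graft}
For every $T$ and $\chi\in\overline{\bb H}{}^T$ there is a unique potential $V=P_T(\chi)$ such that $(\bb C,f)$ is isomorphic to $G_T(\chi)$, the vertex $j$ being the logarithmic singularity in $S_j$. Every potential arises in this way, and it determines the diagonals with $\im\chi_e>0$. Each $P_T$ is continuous and injective.

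Every point $\lambda$ lies in a domain $D$ that $f$ maps univalently onto a round disc $B$, with the following properties. Let $I$ consist of the values $w_j$ at the two or three vertices of a piece containing $\lambda$.
\begin{enumerate}
\item $I\subset\partial B$, and $(f|_D)^{-1}$ tends to infinity at the points of $I$.
\item $f(\lambda)$ lies in the hyperbolic convex hull of $I$ in $B$.
\item The density $\rho(\lambda)$ of the Thurston metric is the hyperbolic density of $D$ at $\lambda$. It is the least such density among the domains containing $\lambda$ that $f$ maps univalently onto round discs.
\end{enumerate}
\end{Thm}

In the chart $F$ we have $(w_i,w_j,w_k,w_l)=(0,1,\infty,-e^{\chi_e})$. Hence $T$ is admissible and
\begin{equation}\label{eq:exact}
X_e=e^{\chi_e},\qquad F=\frac{W_{jk}\,\psi_i}{W_{ji}\,\psi_k}.
\end{equation}
By invariance of domain and (\ref{eq:XW}), $P_T$ is biholomorphic from $\bb H^T$ onto an open set.

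We also need the position of the pieces near infinity. On the end of a strip or triangle at the vertex $j$, the argument of $f-w_j$ is bounded (take $w_j$ finite). By Section \ref{sec:mon}, $\log(f-w_j)=-\xi+O(1)$ on the sheet of the singularity in $S_j$. So that end is asymptotic to the bisector of $S_j$. It follows that the half-plane $(j,j+1)$ lies, near infinity, in any sector slightly larger than the one between the two bisectors. There (\ref{eq:sib}) holds for both $\psi_j$ and $\psi_{j+1}$.

From now on $V=P_T(\chi)$ and $V^\flat=Q_T(\chi)$. We define the \emph{collapsing map} $\kappa$ from the plane of $V$ to the plane of $V^\flat$ as follows.
\begin{itemize}
\item On the flat pieces it is the identity in $\zeta$.
\item On the cusp $\im F\geq1$ of a triangle it is the map $F\mapsto\log\im F$ to the corresponding leg of the tripod. The other two cusps are treated in the same way.
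\item The remaining central region is sent to the centre of the tripod.
\end{itemize}
This map is $1$-Lipschitz from the Thurston metric to $\delta_{V^\flat}$. Each fibre is a connected union of at most $d$ horocyclic arcs or central regions, so its Thurston diameter is at most $C$.

\subsection{WKB Theory}

We compare the Thurston metric with the flat one, first roughly and then precisely.

\begin{Lem}\label{lem:coarse}
We have $|d\xi|\leq\sqrt3\,\rho\,|d\lambda|$. The Thurston distance between $x$ and $y$ is at most $C(1+\delta_V(x,y))$.
\end{Lem}

\begin{proof}
The Kraus-Nehari inequality for the univalent map $(f|_D)^{-1}$ gives $2|V|\leq\frac32\rho^2$. This is the first claim.

For the second we may assume $\delta_V(x,y)\leq1$. After an affine change of variable, $x=0$, $y=1$ and $V=a\prod(\lambda-p)$. A path from $0$ to $1$ meets every circle $|\lambda|=u\leq1$, so
$$\int_0^1|a|^{1/2}\prod\big|u-|p|\big|^{1/2}du\leq\tfrac12 .$$
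Remove from $[0,1]$ the points within $1/(4d)$ of some $|p|$. At least half of the interval remains, and there $|u-|p||\geq(2+|p|)/(16d)$ for every $p$. Hence $|V|\leq C$ on $|\lambda|\leq2$.

Near any $\lambda_0\in[0,1]$ normalize $f$ by $f=f''=0$ and $f'=1$ at $\lambda_0$. By the bound on $V$, $f$ is univalent on a disc of radius $1/C$, and the image contains a disc of radius $1/(4C)$ about $0$. Property 3 gives $\rho\leq8C$ on $[0,1]$.
\end{proof}

Let $r(\lambda)$ be the flat distance from $\lambda$ to the zeros of $V$.

\begin{Lem}\label{lem:local}
There is an absolute constant $r_0\geq1$ with the following property. Suppose $r=r(\lambda_0)\geq r_0$. If $\lambda_0$ lies in a flat piece, then at $\lambda_0$
$$d\zeta=\pm\big(1+O(r^{-2})\big)\,d\xi .$$
If $\lambda_0$ lies in a triangle, then it lies in a cusp, and in the coordinate of that cusp
$$d\log\im F=\pm\re d\xi+O(r^{-2})|d\xi| .$$
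\end{Lem}

\begin{proof}
\emph{Step 1: a local ratio of solutions.} Put $\xi(\lambda_0)=0$. The inverse function $\lambda(\xi)$ is univalent on $|\xi|<r$. The Liouville transformation gives $\Psi_{\xi\xi}=(\frac14+g)\Psi$, where $-2g$ is the Schwarzian of $\lambda(\xi)$. By Kraus-Nehari, $|g|\leq6r^{-2}$ for $|\xi|\leq r/2$.

Setting $\Psi_\pm'/\Psi_\pm=\pm(\frac12+u_\pm)$, we solve the Riccati equations in the form
$$u_+(\xi)=\int_{-r/2}^{\xi}e^{s-\xi}(g-u_+^2)\,ds,\qquad u_-(\xi)=\int_{\xi}^{r/2}e^{\xi-s}(g-u_-^2)\,ds$$
on the set $|\re\xi|+|\im\xi|\leq r/2$. Along straight segments both integral operators have norm at most $\sqrt2$. For large $r$, contraction gives $u_\pm=O(r^{-2})$.

So $\eta=\int_0^\xi(1+u_++u_-)$ is a univalent coordinate with $d\eta=(1+O(r^{-2}))d\xi$. Its range contains the square $|\re\eta|,|\im\eta|\leq r/5$. The function $e^\eta$ is a ratio of solutions, and we take $f=e^\eta$.

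\emph{Step 2: the position of $I$.} Let $D,B,I$ be given by Theorem \ref{thm:graft} at $\lambda_0$. Put $\e=e^{-r/5}$ and $A=\{\e<|w|<1/\e\}$. Consider a path in $B\cap A$ that starts at $f(\lambda_0)=1$ and whose argument stays in $[-2\pi,2\pi]$. Along it $(f|_D)^{-1}$ is given by $\eta=\log w$, because lifts under $f$ are unique. In particular $B$ does not contain the unit circle.

Every point of $B\cap A$ is reached by such a path. Indeed, there is a ray from the origin that meets $B$ in an interval, and such that each non-empty intersection of $B$ with a circle $|w|=u$ is the whole circle or an arc centred on this ray. Therefore $(f|_D)^{-1}$ is bounded on $B\cap A$, and $I\cap A=\emptyset$.

Suppose that $I\subset\{|w|\leq\e\}$. The circle $\partial B$ contains a point $w_*$ of modulus one. The map $w\mapsto w/(1-w/w_*)$ turns $B$ into a half-plane. It sends the convex hull of $I$ to within $O(\e)$ of $0$, and sends $1$ to a point of modulus at least $1/2$. This contradicts property 2. The same argument applies near $\infty$. Hence $I$ meets both $\{|w|\leq\e\}$ and $\{|w|\geq1/\e\}$.

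\emph{Step 3: conclusion.} Replacing $f$ by $1/f$ if necessary, we may assume that exactly one point $w_k\in I$ is near $\infty$. Let $w_i$ be another point of $I$, and put $M=(f-w_i)/(1-f/w_k)$. At $\lambda_0$ we have $M=1+O(\e)$ and $d\log M=(1+O(\e))d\eta$.

In a flat piece $\zeta=\pm\log M+\mathrm{const}$, which gives the first claim. In a triangle $(i,j,k)$ we have $F=M/m$, where $m=O(\e)$ is the value of $M$ at $f=w_j$. Since $0\leq\re F\leq1$, it follows that $1/\im F=O(\e)$. So $\lambda_0$ is in the cusp at $k$, and $d\log\im F=\re d\log F+O(\e)|d\log F|$.
\end{proof}

\section{Proof of the main theorem}

The key point is that $\kappa$ almost preserves both trees.

\begin{Lem}\label{lem:rough}
For $\nu\in\{\re,\im\}$ and all $x,y\in\bb C$,
$$\big|\delta^\nu_V(x,y)-\delta^\nu_{V^\flat}(\kappa x,\kappa y)\big|\leq C .$$
\end{Lem}

\begin{proof}
Let $\gamma$ be the $\delta_V$-geodesic from $x$ to $y$. By (\ref{eq:proj}), its part with $r\leq r_0$ is covered by $d$ intervals of length $2r_0$. By Lemma \ref{lem:coarse} these contribute at most $C$ to $\delta^\nu_{V^\flat}(\kappa x,\kappa y)$. On the rest of $\gamma$, Lemma \ref{lem:local} gives
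$$\kappa^*|\nu(d\zeta)|\leq|\nu(d\xi)|+Cr^{-2}|d\xi| .$$
By (\ref{eq:proj}) again, the integral of $r^{-2}|d\xi|$ over this part is at most $4d/r_0$. Thus $\delta^\nu_{V^\flat}(\kappa x,\kappa y)\leq\delta^\nu_V(x,y)+C$.

For the opposite inequality let $r^\flat(\lambda)$ be the $\delta_{V^\flat}$-distance from $\kappa(\lambda)$ to the image under $\kappa$ of the zeros of $V$. Lemma \ref{lem:coarse} gives $r^\flat\leq C(1+r)$. Use Lemma \ref{lem:local} where $r^\flat$ is large, and $|d\xi|\leq\sqrt3|d\zeta|$ elsewhere. On every flat piece we obtain
\begin{equation}\label{eq:back}
|\nu(d\xi)|\leq|\nu(d\zeta)|+C(1+r^\flat)^{-2}|d\zeta| .
\end{equation}

Now take the $\delta_{V^\flat}$-geodesic from $\kappa x$ to $\kappa y$. The flat pieces are convex and cover the plane of $V^\flat$. So the geodesic splits into at most $2d+1$ segments, each in one piece. Lift each segment to the corresponding piece of $G_T(\chi)$. Join consecutive lifts to each other, and the first and last to $x$ and $y$, inside fibres of $\kappa$. These joins have total flat length at most $C$, by Lemma \ref{lem:coarse}.

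Finally integrate (\ref{eq:back}) over the lifts. By (\ref{eq:proj}) for $V^\flat$, the integral of $(1+r^\flat)^{-2}|d\zeta|$ is at most $2d$. Hence $\delta^\nu_V(x,y)\leq\delta^\nu_{V^\flat}(\kappa x,\kappa y)+C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{The uniform bound.} The map $\kappa$ respects the ends of both trees. For $\nu=\re$, a point that tends to the vertex $j$ along a side goes to the $j$-th end for both potentials. For $\nu=\im$, take $\zeta\to i\infty$ in the half-plane $(j,j+1)$. There $\zeta=\pm\xi+O(1)$ by (\ref{eq:sib}), so the point goes to the end between $S_j$ and $S_{j+1}$ for both potentials. Lemma \ref{lem:rough} and formula (\ref{eq:four}) now give $\dist(V,V^\flat)\leq C$.

\emph{Large actions.} Let $H$ be large. Then $h_e(V)>0$ for all $e\in T$, so $V=Q_T(Z)$ for some $Z\in\bb H^T$. For each triangle and each of its edges $e=(i,k)$ there are now two coordinates normalized at that triangle: the exact one $\zeta$ and the classical one $\xi$. By Section \ref{sec:mon} and (\ref{eq:exact}), $\zeta-\xi$ has limits $m_e(i)$ and $m_e(k)$ in $S_i$ and $S_k$.

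Put $\epsilon_e=m_e(k)-m_e(i)$. This number is the same for the two triangles adjacent to $e$. It vanishes if $e$ is a side, since then (\ref{eq:sib}) holds throughout the half-plane.

Let $e$ be a diagonal. A point of a tree is determined, in a Lipschitz way, by its distances to the ends. By Lemma \ref{lem:rough}, the middle line of the exact strip therefore lies in the classical strip $e$, at distance at least $H/2-C$ from its boundary. On this line $r\geq\max(H,r^\flat)/C$. Lemma \ref{lem:local} and (\ref{eq:proj}) give
$$|\epsilon_e|\leq C\int r^{-2}|d\zeta|\leq C/H .$$

Let $e$ and $e'$ be two edges of a triangle that meet at $i$. Far out in $S_i$ their classical coordinates are opposite. Their exact coordinates are opposite up to $o(1)$, because the two charts are related by $F'=(F-1)/F$. Hence $m_{e'}(i)=-m_e(i)$. Going once round the triangle $(i,j,k)$, we find
$$m_{ik}(i)+m_{ik}(k)=\epsilon_{jk}-\epsilon_{ij}.$$
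The two exact coordinates of a strip add up to $\chi_e$, and the two classical ones to $Z_e$. Therefore
\begin{equation}\label{eq:eps}
\chi_e-Z_e=\tfrac12(\epsilon_{jk}+\epsilon_{li}-\epsilon_{ij}-\epsilon_{kl})=O(1/H).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of the Corollary]
By Theorem \ref{thm:graft} and (\ref{eq:exact}), the potentials with monodromy $w$ are the $P_T(\chi)$ with $T$ admissible and $\chi$ as in (\ref{eq:bsb}). Two labels can give the same potential only if some $\chi_e$ is real, which concerns $O(R^{d-2})$ labels. Since $\sum h_e=\sum\im\chi_e+O(1)$, it remains to count lattice points in $\mathcal N(w)$ simplices.
\end{proof}

\begin{Rem*}
The first bound in Theorem \ref{thm:main} cannot be replaced by $o(1)$ as $|\chi|\to\infty$. Take $d=3$ and $\chi=(0,iR)$. Flipping the first diagonal does not change the exact potential, but multiplies the second cross-ratio by $2^{\pm1}$. So one exact potential has two classical partners whose periods differ by $\log2$, for every $R>0$.
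\end{Rem*}

\section{Proof of the Shapiro-Tater conjecture}

In this section $V=\lambda^4+t\lambda^2+c\lambda+E$ and $T_0=\{02,24,40\}$.

\subsection{Two Properties of the Exact Actions}

\begin{Lem}\label{lem:sum}
If $V=P_{T_0}(\chi)$ with $\chi\in\bb H^3$, then $\chi_{02}+\chi_{24}+\chi_{40}=i\pi c$.
\end{Lem}

\begin{proof}
The sum of the three cycles $c_e$ is homologous to a loop around infinity. Hence $\sum Z_e=\pm i\pi c$ on the image of $Q_{T_0}$. The sign is $+$, because this image contains $\lambda^4+c\lambda$ for $c>0$. For large $H$, (\ref{eq:eps}) gives $\chi_{02}-Z_{02}=\frac12(\epsilon_{40}-\epsilon_{24})$ and its cyclic permutations, so $\sum\chi_e=\sum Z_e$. The identity extends to $\bb H^3$ by analyticity.
\end{proof}

The next lemma is an exact form of the fact that the period ratio of an elliptic curve is not real.

\begin{Lem}\label{lem:tau}
The function $\tau=-\partial_E\chi_{02}/\partial_E\chi_{40}$, with derivatives taken at fixed $t$ and $c$, maps $\bb H^3$ holomorphically into $\bb H$.
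\end{Lem}

\begin{proof}
Normalize $\psi_j$ by its leading term $\lambda^{-1\mp c/2}e^{\mp(\lambda^3/3+t\lambda/2)}$, which does not involve $E$. A dot denotes the derivative with respect to a real increment of $E$, at fixed $\lambda$. Put $g_j=\dot\psi_j/\psi_j$ and $\omega_{ik}=\dot W_{ik}/W_{ik}$. Then $\omega$ vanishes on the sides, and (\ref{eq:XW}) gives $\dot\chi_{02}=\omega_{40}-\omega_{24}$ and its cyclic permutations.

By Cauchy's estimates, $g_j=O(1/\lambda)$ where (\ref{eq:sib}) holds. If $W_{jk}\neq0$, then $g_k=\omega_{jk}+O(1/\lambda)$ in closed subsectors of $S_j$. These estimates may be differentiated in $\lambda$.

\emph{A form with non-negative differential.} For a triangle $(i,j,k)$ define $\zeta=x+i\theta$ by (\ref{eq:zeta}) and (\ref{eq:exact}). Put
$$u=\dot\zeta=g_i-g_k+\mathrm{const}=p+iq .$$
The Thurston metric is $|d\zeta|/\cos\theta$ on the triangle and $|d\zeta|$ on the flat piece $(i,k)$. Let $\sigma$ be the variation of the logarithm of its density on each piece. Then
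$$\sigma=\re u_\zeta+q\tan\theta\ \text{ on the triangle},\qquad\sigma=\re u_\zeta\ \text{ on the flat piece}.$$
On a triangle $\sigma$ does not depend on the chosen edge, and Liouville's equation gives $\Delta\sigma=2\rho^2\sigma$. On a flat piece $\sigma$ is harmonic.

With $*d\sigma=\sigma_xd\theta-\sigma_\theta dx$, define
$$\alpha=\sigma*\!d\sigma\ \text{ on triangles},\qquad\alpha=\sigma*\!d\sigma-q\,dp\ \text{ on flat pieces}.$$
For each strip we fix one of its two coordinates. Since $dp\wedge dq=|u_\zeta|^2dx\wedge d\theta$, we have $d\alpha\geq0$ on every piece.

The form $d\alpha$ does not vanish identically. Otherwise $u$ would be constant on a half-plane $(j,j+1)$. As $\zeta'=\pm W_{j,j+1}/(\psi_j\psi_{j+1})$, both $g_j-g_{j+1}$ and $g_j+g_{j+1}$ would be constant. Then $\dot\psi_j$ would be a multiple of $\psi_j$, contradicting $\dot\psi_j''=V\dot\psi_j+\psi_j$.

\emph{The common boundaries.} On the line $\theta=0$ the two values of $\sigma$ agree. The derivative $\sigma_\theta$ on the triangle exceeds that on the flat piece by $q$, and $dp=\sigma\,dx$. So the two forms $\alpha$ have the same restriction to this line.

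On the upper line of a strip $e$ the same computation applies in the coordinate $\chi_e-\zeta$, for which $u$ becomes $\dot\chi_e-u$. There the form of the triangle exceeds that of the strip by $\im\dot\chi_e\,dp$. The increment of $u$ along this line is $2\omega_e$.

\emph{Infinity.} Near infinity in each piece, $u=O(1)$, $u'=O(\lambda^{-2})$, $u''=O(\lambda^{-3})$, $|\zeta'|\asymp|\lambda|^2$ and $\zeta''=O(\lambda)$. In a cusp we use an edge that ends there, so that $\theta$ is exponentially small. Hence $\sigma=O(\lambda^{-4})$, $|\nabla\sigma|=O(\lambda^2)$ and $|\alpha|=O(\lambda^{-2})$. Also $u_\zeta=O(|\zeta|^{-4/3})$ is integrable along the lines.

Apply Stokes' theorem on each piece to $\beta(|\lambda|/R)\,\alpha$, with $\beta$ a cut-off function. Summing and letting $R\to\infty$, we obtain
$$0<\int d\alpha=2\sum_{e\in T_0}\im\dot\chi_e\,\re\omega_e=2\im\Big((\omega_{40}-\omega_{24})\overline{(\omega_{02}-\omega_{24})}\Big).$$
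Since $\tau=(\omega_{40}-\omega_{24})/(\omega_{02}-\omega_{24})$, the lemma follows.
\end{proof}

\subsection{From Actions to Coefficients}

\begin{Lem}\label{lem:holder}
There is an $\e_0>0$ such that $\dist(V,V')\leq\Lambda\leq\e_0|c(V)|$ implies
$$|t(V)-t(V')|\leq C\,|c(V)|^{-2/15}\Lambda^{4/5}.$$
\end{Lem}

\begin{proof}
Let first $V=Q_T(Z)$ with $Z\in\bb H^T$, and let a dot denote an arbitrary variation. The middle lines $\gamma_e$ of the three strips cut the plane into four regions, each containing one zero $p$. On such a region the function
$$U_p=\frac1{2\sqrt V}\int_p^\lambda\frac{\dot V}{\sqrt V}\,d\lambda$$
is holomorphic, and equals $\dot t/(2\lambda)+O(|\lambda|^{-2}\log|\lambda|)$ at infinity. Its jump across $\gamma_e$ is $\pm\dot Z_e/(2\sqrt V)$. Cauchy's theorem gives
$$2\pi i\,\dot t=\sum_e\pm\dot Z_e\int_{\gamma_e}\frac{d\lambda}{\sqrt V},\qquad\text{so}\qquad\Big|\frac{\partial t}{\partial Z_e}\Big|\leq\int_{\gamma_e}\frac{|d\xi|}{|V|}.$$

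Let $b$ be the Euclidean distance from $\lambda$ to the nearest zero. Integrating along the segment to that zero gives $r\leq8b|V|^{1/2}$. The set of zeros has diameter at least $(|c|/4)^{1/3}$, so $|V|\geq|c|^{1/3}b^3/C$. Together these give $|V|\geq|c|^{2/15}r^{6/5}/C$. On $\gamma_e$ we have $r\geq\im Z_e/2$, and (\ref{eq:proj}) yields
$$|\partial t/\partial Z_e|\leq C|c|^{-2/15}(\im Z_e)^{-1/5}.$$

Now let $Z,Z'\in\overline{\bb H}{}^T$ with $|Z-Z'|\leq C\Lambda$. Join them by the broken line through $Z+i\Lambda(1,1,1)$ and $Z'+i\Lambda(1,1,1)$. The residue $c$ is a linear function of $Z$, so for small $\e_0$ it stays comparable to its initial value. Integrating, and using the continuity of $Q_T$, we obtain the claimed bound for $Q_T(Z)$ and $Q_T(Z')$.

In general $V=Q_T(Z)$ and $V'=Q_{T'}(Z')$. Lower each $\im Z_e$ to $\min(h_e(V),h_e(V'))$, and call the new potential $V''$. By Lemma \ref{lem:cl}, $v(V'')=v(V)$, and $V''=Q_{T'}(Z'')$ with $|Z''-Z'|\leq C\Lambda$. Apply the previous step to the pairs $V,V''$ and $V'',V'$.
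\end{proof}

\subsection{Labelling the Two Sets}

We use two known facts. First, $Y_n$ has $n(n+1)/2$ simple zeros \cite{FOU}. Second, if $Y_n(t)=0$, then for some $E$ the potential $\lambda^4+t\lambda^2+(2n+1)\lambda+E$ has the Stokes data of the rational solution, that is, $w_j=w_{j+3}$ for all $j$ \cite{BCG}.

\begin{proof}[Proof of Theorem \ref{thm:ST}]
\emph{Zeros of $Y_n$.} If $w_j=w_{j+3}$ for all $j$, the only admissible triangulations are $T_0$ and its image under $\lambda\mapsto-\lambda$. In both cases all cross-ratios equal $-1$. Since $c=2n+1>0$, Lemma \ref{lem:sum} selects $T_0$. The potential is therefore $P_{T_0}(\chi')$ with
\begin{equation}\label{eq:YV}
\chi'_e=i\pi(2n_e+1),\qquad n_e\geq0,\qquad\textstyle\sum n_e=n-1 .
\end{equation}
There are $n(n+1)/2$ such triples $\mathbf n$, and distinct zeros have distinct triples. So the triples label the zeros $t'_{\mathbf n}$.

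\emph{The degree of $\Delta_n$.} The exactly solvable levels are the $E$ for which $E-t^2/4$ is an eigenvalue of
$$L=\partial_\lambda^2+(2\lambda^2+t)\partial_\lambda-2n\lambda$$
on the polynomials of degree at most $n$. Let $K_n(t,E)$ be the corresponding characteristic polynomial. With $\lambda=(t/2)^{1/2}y$, the operator $(t/2)^{-1/2}L$ tends to $2(y^2+1)\partial_y-2ny$ as $t\to\infty$. This limit has the eigenfunctions $(y+i)^k(y-i)^{n-k}$, with distinct eigenvalues. Hence $\deg\Delta_n=n(n+1)/2$.

\emph{Zeros of $\Delta_n$.} Fix a triple as in (\ref{eq:YV}). For $s\in\bb H$ put
$$s_{02}=s,\qquad s_{24}=\frac{s-1}s,\qquad s_{40}=\frac1{1-s},\qquad\chi_e(s)=\chi'_e+\log s_e .$$
Each $s_e$ is an automorphism of $\bb H$, and $\sum\log s_e=i\pi$. By Lemma \ref{lem:sum}, the potential $P_{T_0}(\chi(s))$ has $c=2n+2$.

By (\ref{eq:X}) its monodromy is $w=(s,\infty,1,\infty,0,\infty)$. So one solution decays in $S_1$, $S_3$ and $S_5$. By (\ref{eq:sib}) and Liouville's theorem, it equals $e^{\lambda^3/3+t\lambda/2}$ times a polynomial of degree $n$. Thus $s\mapsto(t(s),E(s))$ is an immersion into the curve $K_n=0$. Wherever $dt/ds=0$, the level $E(s)$ is a multiple root of $K_n$.

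The condition $dt/ds=0$ says that $d\chi/ds$ is parallel to $\partial_E\chi$. Both vectors have coordinate sum zero, so the condition reads
\begin{equation}\label{eq:fix}
s_{24}(s)=\tau(\chi(s)).
\end{equation}
Since $\im\chi_e(s)>\pi$, we have
$$\frac{|d\chi_e|}{\im\chi_e}\leq\frac1\pi\,\frac{|ds_e|}{\im s_e}=\frac1\pi\,\frac{|ds|}{\im s}.$$
By Lemma \ref{lem:tau} and the Schwarz-Pick lemma, $\tau$ is $1$-Lipschitz for the maximum of the three hyperbolic distances. Hence $\Phi=s_{24}^{-1}\circ\tau\circ\chi$ contracts the hyperbolic distance of $\bb H$ by the factor $1/\pi$. So (\ref{eq:fix}) has a unique solution $s_{\mathbf n}$, and we put $t_{\mathbf n}=t(s_{\mathbf n})$.

Since $P_{T_0}$ is injective, we have found $n(n+1)/2$ distinct pairs $(t,E)$ at which $K_n$ has a multiple root. The order of vanishing of $\Delta_n$ at $t$ is at least the number of multiple roots there. Comparing with the degree, we see that the $t_{\mathbf n}$ are all the zeros of $\Delta_n$, with their multiplicities.

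\emph{The distance.} Let $s_0=e^{i\pi/3}$. Then $\chi_e(s_0)=i\pi(2n_e+4/3)$, which is within hyperbolic distance $\log n+C$ of $i$. So the distance from $s_0$ to $\Phi(s_0)$ is at most $\log n+C$. By contraction, the distance from $s_0$ to $s_{\mathbf n}$ is at most $C\log n$. It follows that $|\chi(s_{\mathbf n})-\chi'|\leq C\log n$.

Theorem \ref{thm:main} and Lemma \ref{lem:cl} now give
$$\dist\big(P_{T_0}(\chi'),P_{T_0}(\chi(s_{\mathbf n}))\big)\leq C\log n .$$
For large $n$, Lemma \ref{lem:holder} with $c=2n+1$ gives the stated bound. The finitely many remaining values of $n$ are absorbed in the constant.
\end{proof}

\end{document}
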